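\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}

\title{H\"older linearisation of all invariant circles\\ of a typical twist map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a finite-parameter family of exact area-preserving twist maps, at any distance
from integrability. We prove that for almost every $C^r$ perturbation of the potential, every
invariant circle of every map in the family has a Diophantine rotation number, and its dynamics is
conjugate to a rotation by a homeomorphism which is H\"older together with its inverse.
The exponents depend on $r$ only. The result covers circles at the moment of break-up
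and the boundaries of Birkhoff zones of instability.
\end{abstract}

\section{Introduction}

Area-preserving twist maps of the cylinder $\T\times\R$, where $\T=\R/\Z$, arise as return maps of
Hamiltonian systems with two degrees of freedom. An invariant simple closed curve which goes around
the cylinder is called an {\em invariant circle}. These circles are the barriers to transport along
the cylinder. By a theorem of Birkhoff, each of them is the graph of a Lipschitz function \cite{Herman}.

For a nearly integrable map, KAM theory produces many invariant circles. Their rotation numbers are
Diophantine, the dynamics on them is smoothly conjugate to a rotation, and the conjugacies
depend regularly on the rotation number \cite{Poschel}. However, the theory does not describe all
invariant circles. A limit of invariant circles is again an invariant circle. So there is a last circle on
the edge of a zone of instability, and a circle which is destroyed as a parameter grows still exists at
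the critical parameter value. For these circles Birkhoff's theorem only says that the induced circle
map is bi-Lipschitz. This is too weak even for Denjoy's theorem.

Numerical work suggests that much more is true. Critical circles have a self-similar structure
\cite{SK}, and their conjugacies to rotations appear to be H\"older continuous, though not smooth
\cite{OP}. The rotation numbers of boundary circles appear to be badly approximable by rationals
\cite{GMS}. This leads to the following problem: {\em are all invariant circles of a typical twist map,
including the critical ones, Diophantine and H\"older conjugate to rotations?}
Computer-assisted renormalisation gives rigorous information for the golden mean rotation
number, for systems attracted to the critical fixed point \cite{Koch,AK}. We know of no estimate of
this kind which applies to all circles.

The word ``typical'' cannot be omitted. Herman \cite{Herman} constructed twist maps with an invariant
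circle which carries a Denjoy counterexample, and Arnaud \cite{Arnaud} showed that such a circle can
bound a zone of instability. Smooth examples with non-minimal dynamics were found recently
\cite{Wang26,Jacobi}. In the opposite direction, Mather \cite{Mather} proved that a circle with a given
Liouville rotation number can be destroyed by a $C^\infty$-small perturbation; see \cite{Forni,Wang11}
for analytic and finitely smooth versions. These perturbations are adapted to one rotation number,
and they give no information on the dynamics on the circles which survive.

\medskip

In this paper we answer the question positively in every finite smoothness class, with ``typical''
meaning ``almost every''. We add to the generating function an arbitrarily small random $C^r$ potential.
With probability one, all invariant circles are then Diophantine with any exponent larger than $r^2/4$,
and bi-H\"older conjugate to rotations with any exponent smaller than $8/r^3$. Moreover, the union of all
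invariant circles has a H\"older parametrisation by angle and frequency. One null set serves all maps of a
finite-parameter family, so critical parameter values are included.

The proof combines several known ideas. Putting a bump of the potential where an orbit passes only
once is the basic step of Mather's method \cite{Mather}. Uncountably many invariant objects can be
treated at once by showing that the bad perturbations are determined by fewer numbers than there are
parameters. Cheng and Yan \cite{CY} did this for barrier functions, and Gelfreich and Turaev \cite{GT}
for common invariant curves of several cylinder maps. Random series of perturbations, with a union
bound over discretised orbit data, were used by Kaloshin and Hunt \cite{KH}. The new ingredient here is
a pair of estimates, valid at all scales, on the iterates of an interval before its first return
(Proposition~\ref{Prop:main}). They take the place of the distortion estimates of one-dimensional dynamics.

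\medskip

As an example, take the standard family with a small random potential $W\in C^r$, $r\ge5$:
$$
x'=x+y',\qquad y'=y-\frac{K}{2\pi}\sin 2\pi x+W'(x),\qquad 0\le K\le10 .
$$
The circle with the golden mean rotation number exists for small $K$ and does not exist for $K=10$.
So there is a last value $K_c$ for which it exists. Our theorem shows that, almost surely, the circle
at $K=K_c$ is bi-H\"older conjugate to the rotation, with any exponent smaller than $2/r$.
The theorem says nothing about the individual potential $W=0$. It also does not identify the universal
exponents conjectured in \cite{OP}.

\section{Setting, assumptions, and the main theorem}

Let $h_t(x,x')$ be a family of $C^2$ functions on $\R^2$, where $t\in[0,1]^m$ and $m\ge0$.
The case $m=0$ is that of a single map. We assume the following.
\begin{itemize}
\item[{[H1]}] $h_t(x+1,x'+1)=h_t(x,x')$.
\item[{[H2]}] There is $M\ge1$ such that the second derivatives of $h_t$ in $(x,x')$ are bounded
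by $M$ in absolute value, and $\partial_1\partial_2h_t\le-1/M$.
\item[{[H3]}] The function $(t,x,x')\mapsto h_t(x,x')$ is $C^1$.
\end{itemize}
For $W\in C^2(\T)$ put $H(x,x')=h_t(x,x')+W(x)$. The equations
\begin{equation}\label{gen}
y=-\partial_1H(x,x'),\qquad y'=\partial_2H(x,x')
\end{equation}
define a lift $(x,y)\mapsto(x',y')$ of an exact area-preserving twist diffeomorphism $F_{t,W}$ of
$\T\times\R$.

We use Birkhoff's theorem in the following form \cite{Herman}: every homotopically non-trivial
invariant simple closed curve of $F_{t,W}$ is the graph of a Lipschitz function $\gamma:\T\to\R$.
The lift sends $(x,\gamma(x))$ to $(g(x),\gamma(g(x)))$, where $g$ is an increasing homeomorphism of $\R$
with $g(x+1)=g(x)+1$. Its rotation number $\omega\in\R$ is called the rotation number of the circle.
We write $\|\theta\|$ for the distance from $\theta$ to $\Z$, and $|J|$ for the length of an interval $J$.

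\medskip

Now we define the perturbation. Fix an integer $r\ge2$, a number $\kappa>0$, and a smooth function
$\phi$ with compact support in $(0,1)$ such that $\phi(1/2)=1$. Let $\xi_{jk}$ be independent
random variables, uniformly distributed in $[-1,1]$. For $x\in[0,1]$ put
\begin{equation}\label{W}
W(x)=\sum_{j\ge1}w_j\sum_{k=0}^{2^j-1}\xi_{jk}\,\phi(2^jx-k),\qquad w_j=\kappa j^{-2}2^{-rj},
\end{equation}
and extend $W$ periodically. Terms with the same $j$ have disjoint supports. Hence the series converges
in $C^r$, and the $C^r$ norm of $W$ is at most a constant times $\kappa$ for all values of the coefficients.

\begin{theorem}[main theorem]\label{Thm:main}
Let $h_t$ satisfy {\rm[H1]--[H3]}. Almost every $W$ has the following property.
For every $\sigma>r/2$ and $R>0$ there is a constant $C$ such that the statements below hold for all
$t\in[0,1]^m$ and all invariant circles of $F_{t,W}$ with rotation number $|\omega|\le R$.
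\begin{enumerate}
\item The rotation number is Diophantine: $\|k\omega\|\ge C^{-1}k^{-\sigma^2}$ for all $k\ge1$.
\item There is an increasing homeomorphism $\chi$ of $\R$ such that $\chi(0)=0$,
$\chi(x+1)=\chi(x)+1$, $\chi\circ g=\chi+\omega$, and
\begin{equation}\label{holder}
C^{-1}|x-\tilde x|^{\sigma^3}\le|\chi(x)-\chi(\tilde x)|\le C|x-\tilde x|^{1/\sigma^3}
\qquad\mbox{for }|x-\tilde x|\le1 .
\end{equation}
If $\|k\omega\|\ge bk^{-\nu}$ for some $b>0$, $\nu\ge1$ and all $k\ge1$, then $\sigma^3$ can be replaced by
$\sigma\nu$, with a constant which also depends on $b$ and $\nu$.
\item The set $\Omega_t\subset[-R,R]$ of rotation numbers of these circles is closed, and each
$\omega\in\Omega_t$ corresponds to exactly one circle $\gamma_\omega$. With $\psi_\omega=\chi^{-1}$, the map
$$
\Psi(\theta,\omega)=\bigl(\psi_\omega(\theta),\gamma_\omega(\psi_\omega(\theta))\bigr)
$$
is a H\"older continuous homeomorphism of $\T\times\Omega_t$ onto the union of the circles, and
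$F_{t,W}\circ\Psi(\theta,\omega)=\Psi(\theta+\omega,\omega)$. Its H\"older exponent depends on $\sigma$ only.
\end{enumerate}
\end{theorem}

\begin{remark}{\em For every $V\in C^r(\T)$ the family $h_t(x,x')+V(x)$ also satisfies [H1]--[H3].
Thus the exceptional potentials form a null set for every translate of one compactly supported probability
measure on $C^r(\T)$. This is the meaning of ``almost every'' used in the theory of prevalence \cite{HSY}.}
\end{remark}

\begin{remark}{\em We do not expect the exponents to be optimal, but they must depend on $r$.
By KAM theory, a circle of any prescribed Diophantine exponent survives all sufficiently small
$C^r$ perturbations of an integrable twist map once $r$ is large. For the same reason, statement~1
cannot hold with a fixed exponent for typical $C^\infty$ maps.}
\end{remark}

The proof is organised as follows. In Section~\ref{Se:action} we recall that, in the presence of an invariant
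circle, the generating function is a coboundary plus a constant plus a non-negative term which vanishes on the
circle. Suppose that the iterates of an interval become extremely short, in the past and in the future,
before the interval returns. Then the potential on this interval is almost determined by the potential
outside it and by a few numbers. The same happens if the interval returns almost identically.
There are only polynomially many choices for these numbers, so in Section~\ref{Se:exclusion} we can exclude both
events for all circles and all small intervals. Section~\ref{Se:circle} is deterministic. There we show that a
circle map for which neither event occurs is Diophantine and bi-H\"older conjugate to a rotation.

\section{Estimates for the action near an invariant circle}\label{Se:action}

Fix $R>0$. In this section all constants depend only on the family $h_t$ and on $r$, $\kappa$, $\phi$, $R$.
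They do not depend on $t$, on the coefficients $\xi_{jk}$, or on the circle. The next lemma is
classical (see \cite{Herman,MF}); we give the proof because this uniformity is needed.

\begin{lemma}\label{Le:action}
There is a constant $L\ge1$ with the following property. For an invariant circle of $F_{t,W}$ with
$|\omega|\le R$, the functions $g$, $g^{-1}$ and $\gamma$ are $L$-Lipschitz, $|\gamma|\le L$, and
$|g(x)-x|\le R+1$. Moreover, with $u(x)=\int_0^x\gamma$, there is a number $e$ such that
\begin{equation}\label{calib}
H(x,x')=u(x')-u(x)+e+E(x,x'),\qquad 0\le E(x,x')\le ML\,(x'-g(x))^2,
\end{equation}
for all $x,x'\in\R$.
\end{lemma}

\noindent{\em Proof.}
By (\ref{gen}),
\begin{equation}\label{graph}
\gamma(x)=-\partial_1H(x,g(x))=\partial_2H(g^{-1}(x),x).
\end{equation}
Subtract the second equality at two points $x<\tilde x$ and use [H2]. This gives
$$
\bigl(g(\tilde x)-g(x)\bigr)+\bigl(g^{-1}(\tilde x)-g^{-1}(x)\bigr)\le M\,(2M+\max|W''|)\,(\tilde x-x).
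$$
Both terms on the left are positive, so $g$ and $g^{-1}$ are uniformly Lipschitz.
Every lift of a circle homeomorphism satisfies $|g(x)-x-\omega|<1$.
The bounds for $\gamma$ now follow from (\ref{graph}) and [H1]--[H3].

The Lipschitz function $H(x,g(x))+u(x)-u(g(x))$ has zero derivative almost everywhere, by (\ref{graph}).
Let $e$ be its constant value, and define $E$ by the identity in (\ref{calib}). Then $E(x,g(x))=0$ and
$$
\partial_2E(x,x')=\partial_2H(x,x')-\partial_2H(g^{-1}(x'),x').
$$
By [H2], this derivative has the sign of $x'-g(x)$, and its absolute value is at most
$M|g^{-1}(x')-x|\le ML|x'-g(x)|$. Integration in $x'$ gives the bounds for $E$.
\hfill$\Box$

\section{Simultaneous exclusion of degenerate returns}\label{Se:exclusion}

For an open interval $J$ with $0<|J|\le1$, define its {\em return time} by
$$
T(J)=\min\{k\ge1:\ g^k(J)\cap(J+\Z)\ne\emptyset\}\in\{1,2,\dots,\infty\}.
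$$
Then $g^k(J)$ is disjoint from $J+\Z$ whenever $0<|k|<T(J)$. Consequently, any $n\le T(J)$ consecutive
iterates of $J$ have disjoint projections to $\T$, and the sum of their lengths is at most $1$.
Passing to a subinterval does not decrease the return time.

\begin{proposition}\label{Prop:main}
For almost every $W$, and for every $\sigma>r/2$ and $R>0$, there is $c>0$ such that the following holds
for all $t$, all invariant circles of $F_{t,W}$ with $|\omega|\le R$, and all open intervals $J$ with
$0<|J|\le1$.
\begin{itemize}
\item[{\rm[P1]}] If $1\le n_-<T(J)$ and $1\le n_+<T(J)$, then
$$\max\bigl\{|g^{-n_-}(J)|,\ |g^{n_+}(J)|\bigr\}>c\,|J|^\sigma .$$
\item[{\rm[P2]}] If $1\le q\le T(J)$ and $p\in\Z$, then
$$\sup_{x\in J}|g^q(x)-x-p|>c\,\min\{|J|,1/q\}^{\sigma}.$$
\end{itemize}
\end{proposition}

Both inequalities become weaker as $\sigma$ grows. It is therefore enough to consider countably many pairs
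$(\sigma,R)$, and we fix one pair for the rest of this section. Note that $\sigma>1$.
We also fix an integer $N$ such that
\begin{equation}\label{N}
(2\sigma-r)(N-1)>\sigma(9+3m).
\end{equation}

\subsection{Templates and their actions}

Let $2^j>N$ and put $\varepsilon=\varepsilon_j=2^{-\sigma j}$. A {\em block} of level $j$ is an open interval
$$
I=\bigl(k2^{-j},(k+N)2^{-j}\bigr),\qquad 0\le k<2^j .
$$
Its {\em centres} are the points $z_i=(k+i-\frac12)2^{-j}$, $i=1,\dots,N$. Choose an
$\varepsilon^3$-dense subset of $[0,1]^m$ with $O(\varepsilon^{-3m})$ points. For a point $t^*$ of this
set we write $H^*(x,x')=h_{t^*}(x,x')+W(x)$. Let $C_1=2R+L+6$.

We introduce two finite families of variational problems. They do not refer to any invariant circle.
All sequences $(x_k)$ below are required to satisfy $|x_{k+1}-x_k|\le R+2$.

An {\em open template} of level $j$ consists of a block $I$, a point $t^*$, integers
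$1\le n_\pm\le2/\varepsilon$, and numbers $a_\pm,b_\pm\in\varepsilon\Z$ with $|a_\pm|\le C_1/\varepsilon$ and
$|b_\pm|\le C_1$. Its action at a point $z\in I$ is
\begin{equation}\label{open}
B(z)=\inf\Bigl\{\sum_{k=-n_-}^{n_+-1}H^*(x_k,x_{k+1})+b_-(x_{-n_-}-a_-)-b_+(x_{n_+}-a_+)\Bigr\}.
\end{equation}
The infimum is taken over sequences $(x_{-n_-},\dots,x_{n_+})$ such that
$$
x_0=z,\qquad x_k\notin I+\Z\ \mbox{ for }k\ne0,\qquad
|x_{-n_-}-a_-|\le2\varepsilon,\qquad |x_{n_+}-a_+|\le2\varepsilon .
$$

A {\em closed template} of level $j$ consists of a block $I$, a point $t^*$, and integers
$1\le q\le2/\varepsilon$ and $|p|\le C_1/\varepsilon$. Its action at $z\in I$ is
\begin{equation}\label{closed}
B(z)=\inf\sum_{k=0}^{q-1}H^*(x_k,x_{k+1}),
\end{equation}
where $x_0=z$, $x_q=z+p$, and $x_k\notin I+\Z$ for $0<k<q$.

The infimum over an empty set is $+\infty$. Given a constant $C_2$, we call a template {\em flat} if
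all the values $B(z_i)$ are finite and
$$
|B(z_i)-B(z_1)|\le C_2\,\varepsilon^2,\qquad i=2,\dots,N .
$$

\begin{lemma}\label{Le:BC}
For any $C_2$, almost surely there are only finitely many flat templates.
\end{lemma}

\noindent{\em Proof.}
Fix a template of level $j$. The set of admissible sequences does not depend on $W$.
If it is non-empty, then $B(z_i)$ is a continuous function of $W$. So flatness is a measurable event,
and we may assume that all $B(z_i)$ are finite.

Let $\zeta_1,\dots,\zeta_N$ be the coefficients in (\ref{W}) of the level $j$ bumps centred at
$z_1,\dots,z_N$ modulo $1$. Condition on all the other coefficients. Then $W$ is known outside $I+\Z$.
In (\ref{open}) and (\ref{closed}) the function $W$ is evaluated at exactly one point of $I+\Z$, namely at $x_0$.
Therefore
$$
B(z_i)=\beta_i+w_j\zeta_i,
$$
where the numbers $\beta_i$ do not depend on $\zeta_1,\dots,\zeta_N$. It follows that the template is flat with
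probability at most $(C_2\varepsilon^2/w_j)^{N-1}$.

There are $2^j\le\varepsilon^{-1}$ blocks and $O(\varepsilon^{-3m})$ points $t^*$. There are
$O(\varepsilon^{-2})$ pairs $n_\pm$, $O(\varepsilon^{-4})$ pairs $a_\pm$, $O(\varepsilon^{-2})$ pairs $b_\pm$,
and $O(\varepsilon^{-2})$ pairs $(p,q)$. So the number of templates of level $j$ is $O(\varepsilon^{-9-3m})$.
The probability that one of them is flat is at most a constant times
$$
j^{2(N-1)}\,2^{\,j\,[\sigma(9+3m)-(2\sigma-r)(N-1)]}.
$$
By (\ref{N}) this is summable in $j$, and the Borel--Cantelli lemma applies.
\hfill$\Box$

\subsection{A degenerate return produces a flat template}

\begin{lemma}\label{Le:flat}
The constant $C_2$ can be chosen, independently of $j$ and of the coefficients $\xi_{jk}$, so that the following
holds. Consider an invariant circle of $F_{t,W}$ with $|\omega|\le R$ and a block $I$ of level $j$.
Suppose that one of two conditions is satisfied:
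\begin{itemize}
\item[{\rm(a)}] $|g^{-n_-}(I)|\le\varepsilon$ and $|g^{n_+}(I)|\le\varepsilon$ for some $1\le n_\pm<T(I)$;
\item[{\rm(b)}] $|g^q(x)-x-p|\le\varepsilon$ on $I$ for some $p\in\Z$ and $1\le q\le\min\{T(I),2/\varepsilon\}$.
\end{itemize}
Then there is a flat template of level $j$.
\end{lemma}

\noindent{\em Proof.}
All $O(\cdot)$ terms below are uniform in the sense of Section~\ref{Se:action}.
Take $t^*$ with $|t-t^*|\le\varepsilon^3$. By [H1] and [H3], $H^*-H=O(\varepsilon^3)$ in the strip
$|x'-x|\le R+2$. The sums in (\ref{open}) and (\ref{closed}) have at most $4/\varepsilon$ terms, so replacing
$H^*$ by $H$ changes them by $O(\varepsilon^2)$.

In case (a), take the smallest positive $n_+$ and $n_-$ with the stated property. The intervals
$g(I),\dots,g^{n_+-1}(I)$ have disjoint projections and are longer than $\varepsilon$. Hence
$n_+\le1+1/\varepsilon\le2/\varepsilon$, and the same holds for $n_-$. Choose $a_\pm\in\varepsilon\Z$ within
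$\varepsilon$ of $g^{\pm n_\pm}(z_1)$, and $b_\pm\in\varepsilon\Z$ within $\varepsilon$ of $\gamma(a_\pm)$.
By Lemma~\ref{Le:action}, these data form an open template, and
$$
u(x)=u(a_\pm)+b_\pm(x-a_\pm)+O(\varepsilon^2)\qquad\mbox{for }|x-a_\pm|\le2\varepsilon .
$$
Insert (\ref{calib}) into (\ref{open}). The terms with $u$ telescope and the linear terms cancel.
For every admissible sequence, the expression under the infimum equals
$$
u(a_+)-u(a_-)+(n_-+n_+)\,e+\sum_kE(x_k,x_{k+1})+O(\varepsilon^2).
$$
The last sum is non-negative. The orbit $x_k=g^k(z_i)$ is admissible, because $n_\pm<T(I)$ and the two
extreme iterates of $I$ have length at most $\varepsilon$. For this orbit the sum vanishes. Thus
$$
B(z_i)=u(a_+)-u(a_-)+(n_-+n_+)\,e+O(\varepsilon^2),\qquad i=1,\dots,N .
$$

In case (b) we have $|p|\le(R+1)q+1$, so $(I,t^*,q,p)$ is a closed template. Since
$u(z+p)-u(z)=p\,u(1)$, the sum in (\ref{closed}) equals
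$$
p\,u(1)+qe+\sum_kE(x_k,x_{k+1})+O(\varepsilon^2).
$$
The sequence $z_i,\,g(z_i),\dots,g^{q-1}(z_i),\,z_i+p$ is admissible because $q\le T(I)$.
Only its last step contributes to $\sum E$, and by (\ref{calib}) it contributes at most $ML\varepsilon^2$.
Since $E\ge0$, we obtain $B(z_i)=p\,u(1)+qe+O(\varepsilon^2)$.

In both cases the values $B(z_i)$ differ by $O(\varepsilon^2)$, as required.
\hfill$\Box$

\medskip

\noindent{\em Proof of Proposition~\ref{Prop:main}.}
Take $C_2$ from Lemma~\ref{Le:flat}. By Lemma~\ref{Le:BC}, almost surely there is $j_0$ such that no
template of level $j\ge j_0$ is flat. Put $c=\min\{2^{-j_0},1/(2N+2)\}^\sigma$.

Let $\ell=|J|$ in the case of [P1], and $\ell=\min\{|J|,1/q\}$ in the case of [P2].
Let $j$ be the smallest integer such that $j\ge j_0$ and $(N+1)2^{-j}\le\ell$. Then $2^j>N$ and
$\varepsilon_j\ge c\,\ell^\sigma$. After an integer translation, $J$ contains a block $I$ of level $j$,
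and $T(I)\ge T(J)$.

If [P1] fails, then $I$ satisfies condition (a) of Lemma~\ref{Le:flat}. If [P2] fails, then $I$ satisfies
condition (b), since $q\le1/\ell\le2^j\le1/\varepsilon_j$. In either case there is a flat template of level
$j\ge j_0$, which is a contradiction.
\hfill$\Box$

\section{Arithmetic and regularity of the dynamics on the circles}\label{Se:circle}

We now deduce Theorem~\ref{Thm:main}. Fix $W$, $\sigma$, $R$ and $c$ as in Proposition~\ref{Prop:main}.
The letter $C$ denotes constants which may depend on these data, but not on $t$ or on the circle.

\subsection{Return times and the existence of a conjugacy}

\begin{lemma}\label{Le:return}
Every open interval $J$ with $0<|J|\le1$ satisfies
\begin{equation}\label{return}
T(J)\le C|J|^{-\sigma}.
\end{equation}
The rotation number $\omega$ is irrational, and $g$ is conjugate to the rotation by $\omega$.
\end{lemma}

\noindent{\em Proof.}
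Let $1\le n<T(J)$. One of the intervals $g(J),\dots,g^n(J)$ has length at most $1/n$, and so has one of
$g^{-1}(J),\dots,g^{-n}(J)$. By [P1], $1/n>c|J|^\sigma$. This proves (\ref{return}). In particular, no
interval has infinite return time.

Suppose that $\omega=p/q$ in lowest terms. Then $g^q-p$ has fixed points. If it is not the identity, take a
component $U$ of the complement of its fixed point set, a point $x\in U$, and the open interval $J$ between $x$
and $g^q(x)-p$. The iterates of $J$ under $g^q-p$ are disjoint and lie in $U$. Also $g^k(U)$ is disjoint from
$U+\Z$ unless $q$ divides $k$. Hence $T(J)=\infty$, which is impossible. If $g^q-p$ is the identity, then a short
interval has return time $q$, and this contradicts [P2].

Thus $\omega$ is irrational. By Poincar\'e's theorem there is a continuous non-decreasing function $\chi$ with
$\chi(x+1)=\chi(x)+1$ and $\chi\circ g=\chi+\omega$. An interval on which $\chi$ is constant would have infinite
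return time. So $\chi$ is a homeomorphism.
\hfill$\Box$

\medskip

We normalise $\chi$ by $\chi(0)=0$ and write $\mu(J)=|\chi(J)|$. Then
\begin{equation}\label{Tmu}
T(J)=\min\{k\ge1:\ \|k\omega\|<\mu(J)\}.
\end{equation}

\subsection{The Diophantine condition}

Let $p_n/q_n$, $n\ge0$, be the convergents of $\omega$, with $q_0=1$, and let $\eta_n=|q_n\omega-p_n|$.
We use the standard inequalities
\begin{equation}\label{cf}
\frac1{2q_{n+1}}<\eta_n<\frac1{q_{n+1}},\qquad \|k\omega\|\ge\eta_n\quad\mbox{for }0<k<q_{n+1}.
\end{equation}
Divide $[0,1]$ into $2q_n$ intervals of equal measure $\mu$, and let $J_n$ be the interior of the longest one.
By (\ref{Tmu}) and (\ref{cf}),
\begin{equation}\label{Jn}
\mu(J_n)=\frac1{2q_n},\qquad |J_n|\ge\frac1{2q_n},\qquad T(J_n)\ge q_n .
\end{equation}

\noindent{\em Proof of statement 1.}
Apply [P2] to $J_n$ with $q=q_n$ and $p=p_n$. We get a point $x$ such that the open interval $D$ between $x$ and
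$g^{q_n}(x)-p_n$ has length $|D|>c\,(2q_n)^{-\sigma}$. On the other hand $\mu(D)=\eta_n<1$, so $|D|<1$, and
$T(D)\ge q_{n+1}$ by (\ref{Tmu}) and (\ref{cf}). Now (\ref{return}) gives
$$
q_{n+1}\le C|D|^{-\sigma}\le C\,q_n^{\sigma^2}\qquad\mbox{for all }n\ge0 .
$$
Given $k\ge1$, choose $n$ with $q_n\le k<q_{n+1}$. Then $\|k\omega\|>1/(2q_{n+1})\ge C^{-1}k^{-\sigma^2}$.
\hfill$\Box$

\subsection{H\"older estimates for the conjugacy}

Assume that $\|k\omega\|\ge bk^{-\nu}$ for all $k\ge1$. By statement 1, we can always take $\nu=\sigma^2$ with $b$
independent of the circle. In this subsection the constants may also depend on $b$ and $\nu$.

\begin{lemma}\label{Le:dense}
For $0<\rho\le1$ let $q(\rho)$ be the smallest denominator $q_n\ge2/\rho$. Then $q(\rho)\le C\rho^{-\nu}$.
For every $\theta$ there are integers $1\le k_\pm<q(\rho)$ such that $\|\theta-k_+\omega\|<\rho$ and
$\|\theta+k_-\omega\|<\rho$.
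\end{lemma}

\noindent{\em Proof.}
We have $n\ge1$ and $q_{n-1}<2/\rho$, so $q_n<1/\eta_{n-1}\le q_{n-1}^\nu/b\le C\rho^{-\nu}$.
For $1\le k<q_n$, the points $kp_n/q_n$ run over all non-zero multiples of $1/q_n$ in $\T$. Every point of $\T$ is
within $1/q_n$ of such a multiple, and $|k\omega-kp_n/q_n|<1/q_n$. Apply this to $\theta$ and to $-\theta$.
\hfill$\Box$

\medskip

\noindent{\em Proof of statement 2.}
Let $J$ be an open interval with $0<|J|\le1$. By (\ref{Tmu}) and (\ref{return}),
$$
\mu(J)>\|T(J)\,\omega\|\ge b\,T(J)^{-\nu}\ge C^{-1}|J|^{\sigma\nu}.
$$
This is the lower bound.

For the upper bound, put $\rho=\mu(J)/4$ and $q_n=q(\rho)$. The interval $J_n$ from (\ref{Jn}) has
$\mu(J_n)\le\rho/4$. By Lemma~\ref{Le:dense}, there are $1\le n_\pm<q_n$ such that the rotations by $n_+\omega$
and by $-n_-\omega$ bring the centre of $\chi(J_n)$ within $\rho$ of the centre of $\chi(J)$, modulo $1$.
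Hence each of $g^{n_+}(J_n)$ and $g^{-n_-}(J_n)$ lies in an integer translate of $J$. Since $n_\pm<T(J_n)$,
we can apply [P1] to $J_n$:
$$
|J|>c\,|J_n|^\sigma\ge c\,(2q_n)^{-\sigma}\ge C^{-1}\mu(J)^{\sigma\nu}.
$$
Taking $\nu=\sigma^2$ in the two bounds gives (\ref{holder}).
\hfill$\Box$

\subsection{Dependence on the rotation number}

\noindent{\em Proof of statement 3.}
Put $\nu=\sigma^2$ and $\alpha=\sigma^{-3}$. Consider two different invariant circles $\gamma$, $\tilde\gamma$ of
the same map, with rotation numbers $\omega,\tilde\omega\in[-R,R]$. We mark all objects related to the second
circle by a tilde. The dynamics on each circle is minimal, so the circles are disjoint, and we may assume
$\tilde\gamma>\gamma$. By (\ref{graph}) and [H2],
\begin{equation}\label{twist}
\tilde g>g,\qquad \tilde\gamma-\gamma\le M(\tilde g-g).
\end{equation}
Let $d=\max(\tilde g-g)\le2R+2$, and let $G=\chi\circ\tilde g\circ\chi^{-1}$. The rotation number of $G$ is
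$\tilde\omega$.

We first bound $d$ in terms of $\tilde\omega-\omega$. The function $\tilde g-g$ is $L$-Lipschitz, so it is at
least $d/2$ on an interval of length $d/L$. By the lower bound in (\ref{holder}), there is
$\rho=C^{-1}d^{1/\alpha}\le1/4$ and an arc $\Delta\subset\T$ of length $4\rho$ such that
$$
G(\theta)\ge\theta+\omega\ \mbox{ for all }\theta,\qquad
G(\theta)\ge\theta+\omega+2\rho\ \mbox{ for }\theta\in\Delta .
$$
For any $\theta$, the sequence $s_k=G^k(\theta)-\theta-k\omega$ is non-negative and non-decreasing.
By Lemma~\ref{Le:dense}, the point $\theta+k\omega$ lies in the left half of $\Delta$ for some $k<q=q(\rho)$.
Either $s_k\ge2\rho$, or $G^k(\theta)\in\Delta$ and then $s_{k+1}\ge2\rho$. So $s_q\ge2\rho$ for every $\theta$.
It follows that $\tilde\omega-\omega\ge2\rho/q\ge C^{-1}\rho^{1+\nu}$, that is,
\begin{equation}\label{d}
d\le C\,\delta^{\alpha/(1+\nu)},\qquad\mbox{where }\delta=\tilde\omega-\omega>0 .
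\end{equation}
In particular, different circles have different rotation numbers.

Next we compare $\psi=\chi^{-1}$ with $\tilde\psi=\tilde\chi^{-1}$. It is enough to consider $\delta\le1$.
Let $\beta=\alpha^2/(1+\nu)<1$. By (\ref{d}) and the upper bound in (\ref{holder}),
$0\le G(\theta)-\theta-\omega\le C\delta^\beta$ for all $\theta$. Put $\rho_1=\delta^{\beta/(1+\nu)}$.
Given $\theta$, Lemma~\ref{Le:dense} provides integers $l$ and $1\le k\le C\rho_1^{-\nu}$ with
$|k\omega-l-\theta|<\rho_1$. Since $k\delta\le k\delta^\beta\le C\rho_1$, both $k\tilde\omega-l$ and $G^k(0)-l$
are within $C\rho_1$ of $\theta$. The normalisation $\psi(0)=\tilde\psi(0)=0$ gives
$$
\tilde\psi(k\tilde\omega-l)=\tilde g^k(0)-l=\psi\bigl(G^k(0)-l\bigr).
$$
Both $\psi$ and $\tilde\psi$ are $\alpha$-H\"older, so $|\tilde\psi(\theta)-\psi(\theta)|\le C\rho_1^\alpha$.
Together with (\ref{holder}), (\ref{twist}), (\ref{d}) and the Lipschitz bound for $\gamma$, this shows that
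$\Psi$ is H\"older continuous with exponent $\alpha^3/(1+\nu)^2$.

Finally, the functions $\gamma_\omega$ are uniformly bounded and uniformly Lipschitz by Lemma~\ref{Le:action}.
A uniform limit of invariant graphs is an invariant graph, and the rotation number depends continuously on the
circle map. Hence $\Omega_t$ is closed. The map $\Psi$ is a continuous bijection of the compact set
$\T\times\Omega_t$ onto the union of the circles, so it is a homeomorphism. The relation
$F_{t,W}\circ\Psi(\theta,\omega)=\Psi(\theta+\omega,\omega)$ follows from $\chi\circ g=\chi+\omega$.
This completes the proof of Theorem~\ref{Thm:main}.
\hfill$\Box$

\end{document}
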